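\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}{Claim}
\numberwithin{equation}{section}

\newcommand{\U}{\mathcal U}
\newcommand{\Z}{\mathcal Z}
\newcommand{\Hh}{\mathcal H}
\newcommand{\MM}{\mathbb M}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}

\begin{document}
\title{Solid von Neumann algebras are $\omega$-solid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that solidity and $\omega$-solidity are equivalent, for von Neumann algebras of arbitrary type. This solves a problem recorded by Houdayer and Raum. In particular, a subalgebra of a solid II$_1$ factor has weak spectral gap as soon as it has no amenable direct summand. For tracial algebras we also prove the equivalence relative to a subalgebra. Both results come from a theorem on bimodules, which turns asymptotic commutation with a weakly null net of unitaries into uniform almost commutation with a diffuse subalgebra.
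\end{abstract}

\maketitle

\section{Introduction}

\emph{Solidity} was introduced by Ozawa, who established it for the von Neumann algebras of hyperbolic groups (\cite{Oz04}). A diffuse von Neumann algebra $M$ is solid if every subalgebra $Q\subset M$ with expectation such that $Q'\cap M$ is diffuse must be amenable. Popa gave a second proof for free group factors, based on spectral gap (\cite{Po07}).

There is an asymptotic version of this property. Fix a non-principal ultrafilter $\omega$ on $\mathbb N$. Then $M$ is \emph{$\omega$-solid} if every subalgebra $Q\subset M$ with expectation such that $Q'\cap M^\omega$ is diffuse must be amenable. Ozawa proved $\omega$-solidity for finite algebras with property (AO) (\cite{Oz10}), and Houdayer and Raum removed the finiteness assumption (\cite{HR15}). Kumar and Wirth recently obtained it from the existence of suitable derivations (\cite{KW26}).

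Every $\omega$-solid algebra is solid. The converse is stated as an open problem in the introduction of \cite{HR15}, and for II$_1$ factors it is Problem 44 in \cite{KE25}. The closest known result is an argument of Popa in \cite[Proposition 7]{Oz04}. As Houdayer and Raum point out, it treats the case $Q=M$: a solid finite algebra with property Gamma is amenable. For the extension of that argument to arbitrary type, see \cite[Section 3]{HU16}. Our first result settles the problem.

\begin{theorem}\label{thm:solid}
A diffuse $\sigma$-finite von Neumann algebra is solid if and only if it is $\omega$-solid.
\end{theorem}

A tracial inclusion $Q\subset M$ has \emph{weak spectral gap} if $Q'\cap M^\omega=(Q'\cap M)^\omega$ (\cite{Po12}). Tan showed that a separable II$_1$ factor has weak spectral gap in all of its tracial extensions exactly when it has property (T) (\cite{Ta23}). In a solid extension, non-amenability turns out to be enough.

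\begin{corollary}\label{cor:gap}
Let $M$ be solid, and let $Q\subset M$ be a subalgebra with expectation which has separable predual and no amenable direct summand. Then $Q'\cap M^\omega$ is discrete and equal to $Q'\cap M$. In particular, if $M$ is tracial then $Q\subset M$ has weak spectral gap.
\end{corollary}

We then consider solidity relative to a subalgebra. The terminology is recalled in Section \ref{sec:intertwining}.

\begin{theorem}\label{thm:relative}
For a separable tracial von Neumann algebra $M$ and a subalgebra $L\subset M$, the following are equivalent:
\begin{enumerate}
\item for every projection $p\in M$ and every subalgebra $A\subset pMp$ with $A\nprec_M L$, the algebra $A'\cap pMp$ is amenable relative to $L$;
\item for every projection $p\in M$, every subalgebra $Q\subset pMp$ with $Q'\cap pM^\omega p\nprec_{M^\omega}L^\omega$ is amenable relative to $L$.
\end{enumerate}
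\end{theorem}

Both theorems reduce to a statement about bimodules, in which neither solidity nor amenability appears. Its tracial form is the following.

\begin{theorem}\label{thm:bimodule}
Let $M$ be a diffuse tracial von Neumann algebra and $\eta$ a vector in an $M$-$M$-bimodule. Suppose that $\|u_i\eta-\eta u_i\|\to0$ for a net of unitaries $u_i\in M$ converging weakly to $0$. Then $\eta$ is a norm limit of vectors each of which is central for some diffuse abelian subalgebra of $M$.
\end{theorem}

When $Q=M$, one builds a diffuse algebra by choosing almost central projections one at a time. This works because each new projection almost commutes with the earlier ones, which lie in $Q$. For a proper subalgebra $Q$ this reason disappears, and two projections that almost commute with $Q$ may well be free. We split $Q'\cap M^\omega$ according to its type and treat the two parts differently.

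For the type II$_1$ part our argument resembles the method by which Tan constructs weakly mixing bimodules in \cite[Section 4, Claim 3]{Ta23}. There, infinitely many maps close to the identity are composed, each chosen after the previous ones, and the limit has exactly a property that the individual maps have only approximately. Infinite products of completely positive maps go back to Peterson and Popa (\cite{PP05}). Our maps are inner automorphisms. They need not converge on $M$, but they converge on the given vector, and the limit commutes exactly with a copy of the hyperfinite II$_1$ factor. This step is a relative of McDuff's theorem (\cite{Mc70}) and of Gabe's intertwining argument for $\mathcal O_2$-stable homomorphisms of C$^*$-algebras (\cite{Ga20}).

For the type I part we show that the center of $Q'\cap M^\omega$ lies in $N^\omega$, where $N=(Q'\cap M^\omega)'\cap M$. The averaging used for this is modeled on the one for the bicentralizer in \cite{Ha87}. Inside $N$, the one-at-a-time construction works again.

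\medskip
{\it Organization of the paper.} Section \ref{sec:prelim} fixes notation and collects known facts. In Section \ref{sec:solid} we derive Theorems \ref{thm:solid} and \ref{thm:relative} and Corollary \ref{cor:gap} from the general form of Theorem \ref{thm:bimodule}. That result is proved in Section \ref{sec:bimodule}.

\section{Preliminaries}\label{sec:prelim}

The von Neumann algebras we start from are $\sigma$-finite, and subalgebras are unital von Neumann subalgebras of the indicated algebra or corner. We write $(M)_1$, $\U(M)$ and $\Z(M)$ for the unit ball, the unitary group and the center. A \emph{symmetry} is a self-adjoint unitary. An algebra is \emph{discrete} if it is a direct sum of type I factors. A subalgebra is \emph{with expectation} if it is the range of a faithful normal conditional expectation. By Takesaki's theorem, this holds for every subalgebra invariant under the modular group of a faithful normal state. An algebra containing a diffuse subalgebra with expectation is diffuse, and so is every maximal abelian subalgebra of a diffuse algebra. We use that amenability is equivalent to injectivity.

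An \emph{$M$-$M$-bimodule} is a Hilbert space with commuting normal left and right actions of $M$. The standard form $L^2(M)$ is an example. Its positive cone is closed, convex and invariant under $\zeta\mapsto u\zeta u^*$ for $u\in\U(M)$. A positive vector $\zeta$ has equal left and right supports $e$, and $\zeta M$ is dense in $eL^2(M)$. For a faithful normal state $\vp$, with positive vector $\xi_\vp$, put $\|x\|_\vp=\|x\xi_\vp\|$. This norm defines the strong topology on bounded sets.

We often use the following averaging argument.

\begin{lemma}\label{lem:average}
Let $\mathcal G\subset\U(M)$ be a group and $\Xi$ a vector in an $M$-$M$-bimodule with $\|g\Xi g^*-\Xi\|\le\eps$ for all $g\in\mathcal G$. The closed convex hull of $\{g\Xi g^*:g\in\mathcal G\}$ contains a $\mathcal G''$-central vector $\Xi'$, and $\|\Xi'-\Xi\|\le\eps$. Consequently $\|u\Xi u^*-\Xi\|\le2\eps$ for all $u\in\U(\mathcal G'')$.
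\end{lemma}

\begin{proof}
The unique element of minimal norm in the hull commutes with $\mathcal G$, and hence with $\mathcal G''$ by normality.
\end{proof}

\subsection{Ultrapowers}\label{sec:ultra}
Let $I_\omega$ be the set of bounded sequences in $M$ that tend to $0$ $*$-strongly along $\omega$. The \emph{Ocneanu ultrapower} $M^\omega$ is the quotient by $I_\omega$ of the algebra of bounded sequences that multiply $I_\omega$ into itself on both sides (see \cite{AH14}). For tracial $M$ it is the usual ultrapower. The formula $E_M((a_n)^\omega)=\text{weak}^*\text{-}\lim_\omega a_n$ defines a faithful normal conditional expectation onto $M$. We put $\vp^\omega=\vp\circ E_M$. The modular group of $\vp^\omega$ restricts to that of $\vp$ on $M$.

The centralizer $(M^\omega)^{\vp^\omega}$ is a finite von Neumann algebra with trace $\vp^\omega$. A bounded sequence $(a_n)$ represents one of its elements if and only if
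\[
\lim_\omega\|a_n\xi_\vp-\xi_\vp a_n\|=0.
\]
This follows from \cite[Lemma 4.36]{AH14}, \cite[Proposition 2.2]{HR15} and the Powers--St\o rmer inequality.

Self-adjoint contractions and unitaries of $M^\omega$ are represented by sequences of the same kind. The same holds for symmetries, in the following precise way. Let $\operatorname{sgn}t=1$ for $t\ge0$ and $\operatorname{sgn}t=-1$ for $t<0$. Since $|\operatorname{sgn}t-t|\le1-t^2$ on $[-1,1]$, if self-adjoint contractions $y_n$ represent a symmetry, then the symmetries $\operatorname{sgn}y_n$ represent it too.

We need the following extension of \cite[Lemma 2.7]{Io15}.

\begin{theorem}[{\cite[Theorem 2.3]{HR15}}]\label{thm:HR}
Let $E_Q:M\to Q$ be a faithful normal conditional expectation, where $Q$ has separable predual. Let $z$ be the largest central projection of $Q'\cap M^\omega$ such that $(Q'\cap M^\omega)z$ is discrete. Then $z\in\Z(Q'\cap M)$ and $(Q'\cap M^\omega)z=(Q'\cap M)z$. Moreover, $(Q'\cap(M^\omega)^{\vp^\omega})(1-z)$ is diffuse for every faithful normal state $\vp=\vp\circ E_Q$.
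\end{theorem}

\subsection{The asymptotic commutant of a vector}\label{sec:B}
Fix a faithful normal state $\vp$ on $M$, an $M$-$M$-bimodule $\Hh$ and a vector $\eta\in\Hh$. Put $\xi=\xi_\vp$ and $\Xi=(\xi,\eta)\in L^2(M)\oplus\Hh$, and define
\[
\ell(a)=\max\big\{\|a\Xi-\Xi a\|,\ \|a^*\Xi-\Xi a^*\|\big\}\qquad(a\in M).
\]
This seminorm is $*$-strongly continuous on bounded sets, and $\ell(ab)\le\ell(a)\|b\|+\|a\|\ell(b)$. For a unitary $u$ we have $\ell(u)=\|u\Xi u^*-\Xi\|$. The \emph{asymptotic commutant} of $\Xi$ is
\[
B=\big\{(a_n)^\omega:\ (a_n)\text{ is bounded and }\lim_\omega\ell(a_n)=0\big\}.
\]
By Section \ref{sec:ultra}, $B$ is a unital $*$-subalgebra of $(M^\omega)^{\vp^\omega}$. The continuity of $\ell$ shows that every representing sequence of an element of $B$ satisfies $\lim_\omega\ell(a_n)=0$, and that the unit ball of $B$ is closed for $\|\cdot\|_{\vp^\omega}$. So $B$ is a finite von Neumann algebra with trace $\vp^\omega$.

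\subsection{Anticommuting symmetries}\label{sec:clifford}
Any $2m$ pairwise anticommuting symmetries $s_1,\dots,s_{2m}$ generate a unital copy of $\MM_{2^m}(\mathbb C)$, and are the images of a fixed system of generators of that algebra. We use two consequences for a finite von Neumann algebra $P$. First, any two such $2m$-tuples in $P$ are unitarily conjugate, because any two unital embeddings of a matrix algebra into $P$ are. Second, $P$ is of type II$_1$ if and only if it contains an infinite sequence of pairwise anticommuting symmetries. Such a sequence generates a copy of the hyperfinite II$_1$ factor.

\subsection{Intertwining and relative amenability}\label{sec:intertwining}
This subsection is used only for the relative results and Corollary \ref{cor:intersection}. Let $(M,\tau)$ be tracial, and let $P\subset pMp$ and $L\subset M$ be subalgebras. One writes $P\prec_M L$ if $pL^2(M)$ contains a non-zero $P$-$L$-subbimodule of finite dimension over $L$. Let $\mathcal G\subset\U(P)$ be any group generating $P$. By Popa's criterion (\cite[Theorem 2.1 and Corollary 2.3]{Po06}), $P\nprec_M L$ if and only if there is a net $(u_i)$ in $\mathcal G$ with
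\begin{equation}\label{eq:popa}
\|E_L(xu_iy)\|_2\to0\quad\text{for all }x,y\in M.
\end{equation}

\begin{lemma}\label{lem:intertwining}
\begin{enumerate}
\item $P_1\oplus P_2\nprec_M L$ if and only if $P_1\nprec_M L$ and $P_2\nprec_M L$.
\item If $P=\MM_k(\mathbb C)\otimes P_0$ and $P\nprec_M L$, then $P_0\nprec_M L$.
\item If $P$ is of type I and $P\nprec_M L$, then $\Z(P)\nprec_M L$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is immediate from the definition. If $\mathcal K$ is a $P_0$-$L$-subbimodule of finite dimension over $L$, then the closure of $\sum_{i,j}e_{ij}\mathcal K$ is a $P$-$L$-subbimodule of finite dimension over $L$. This gives (2). For (3), cut a non-zero $\Z(P)$-$L$-subbimodule by the unit of a homogeneous summand of $P$ that does not annihilate it, and apply (1) and (2).
\end{proof}

Following \cite{OP10}, $P$ is \emph{amenable relative to $L$} if there is a $P$-central positive functional on $p\langle M,e_L\rangle p$ whose restriction to $pMp$ is $\tau$.

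\section{Solidity and weak spectral gap}\label{sec:solid}

In this section we assume Theorem \ref{thm:main} and Proposition \ref{prop:relative}, which are proved in Section \ref{sec:bimodule}.

We first note that a corner $eMe$ of a solid algebra is solid. Indeed, let $P\subset eMe$ be with expectation and have diffuse relative commutant. Then $P\oplus\mathbb C(1-e)\subset M$ is with expectation, and its relative commutant $(P'\cap eMe)\oplus(1-e)M(1-e)$ is diffuse. Hence $P$ is amenable.

\begin{proof}[Proof of Theorem \ref{thm:solid}]
If $Q\subset M$ is with expectation, then so is $Q'\cap M\subset Q'\cap M^\omega$. Therefore $\omega$-solidity implies solidity.

Conversely, let $M$ be solid, let $E_Q:M\to Q$ be a faithful normal conditional expectation, and suppose that $Q'\cap M^\omega$ is diffuse. Choose a faithful normal state $\vp=\vp\circ E_Q$ and put $\xi=\xi_\vp$. Fix a finite set $F\subset(Q)_1$ and $0<\eps<1$.

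The algebra $Q_0$ generated by $\{\sigma_t^\vp(x):x\in F,\ t\in\mathbb R\}$ has separable predual and is the range of a $\vp$-preserving expectation. Since $Q'\cap M^\omega\subset Q_0'\cap M^\omega$ is with expectation, $Q_0'\cap M^\omega$ is diffuse. By Theorem \ref{thm:HR}, so is $Q_0'\cap(M^\omega)^{\vp^\omega}$. Define $\ell$ and $B$ using $\eta=(x\xi)_{x\in F}\in L^2(M)^{\oplus F}$. The identity
\[
ax\xi-x\xi a=(ax-xa)\xi+x(a\xi-\xi a)
\]
shows that $Q_0'\cap(M^\omega)^{\vp^\omega}\subset B$, so $B$ is diffuse. Theorem \ref{thm:main} gives a diffuse abelian subalgebra $A\subset M$ with $\ell(u)\le\eps$ for all $u\in\U(A)$. For such $u$ and $x\in F$,
\[
\|uxu^*-x\|_\vp\le\|ux(u^*\xi-\xi u^*)\|+\|ux\xi u^*-x\xi\|\le2\eps.
\]
Averaging $uxu^*$ against an invariant mean on the abelian group $\U(A)$ gives a unital completely positive map $T:M\to A'\cap M$ with
\begin{equation}\label{eq:T}
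\|T(x)-x\|_\vp\le2\eps\quad(x\in F).
\end{equation}

By Lemma \ref{lem:average} there is a positive $A$-central vector $\zeta\in L^2(M)$ with $\|\zeta-\xi\|\le\eps$. Its support $e$ is non-zero and commutes with $A$, and
\begin{equation}\label{eq:e}
\|1-e\|_\vp=\|(1-e)(\xi-\zeta)\|\le\eps.
\end{equation}
The functional $\psi=\langle\,\cdot\,\zeta,\zeta\rangle$ is faithful on $eMe$, and the diffuse algebra $Ae$ lies in its centralizer. So $P=(Ae)'\cap eMe$ is with expectation in $eMe$, and $P'\cap eMe$ contains $Ae$ with expectation. As $eMe$ is solid, $P$ is injective. Hence the map $Q\ni x\mapsto eT(x)e\in P$ extends to a completely positive contraction $S_{F,\eps}:\mathcal B(L^2(M))\to P$.

Now let $F$ increase and $\eps$ decrease to $0$. By \eqref{eq:T} and \eqref{eq:e}, $S_{F,\eps}(x)\to x$ strongly for every $x\in Q$. Any point-weak$^*$ cluster point of the maps $E_Q\circ S_{F,\eps}$ is therefore a conditional expectation of $\mathcal B(L^2(M))$ onto $Q$. Thus $Q$ is injective.
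\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:gap}]
Let $z$ be as in Theorem \ref{thm:HR}, let $\vp=\vp\circ E_Q$, and suppose that $f=1-z\neq0$. The modular group of $\vp$ preserves $Q'\cap M$ and fixes its center, so it fixes $f$. Hence $Qf\subset fMf$ is with expectation. Its relative commutant in $(fMf)^\omega$ is $(Q'\cap M^\omega)f$, which is diffuse. Theorem \ref{thm:solid} applied to $fMf$ shows that $Qf$ is amenable. But $Qf$ is isomorphic to a direct summand of $Q$. So $z=1$, which proves the first assertion. In the tracial case, the second follows from $Q'\cap M\subset(Q'\cap M)^\omega\subset Q'\cap M^\omega$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:relative}]
Assume (2), and let $A\nprec_M L$. Applying \eqref{eq:popa} in each coordinate shows that $A^\omega\nprec_{M^\omega}L^\omega$. Since $A^\omega$ commutes with $Q=A'\cap pMp$, this algebra is amenable relative to $L$.

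Assume (1), and let $Q'\cap pM^\omega p\nprec_{M^\omega}L^\omega$. Fix a finite set $F\subset Q$ and $\eps>0$. Consider the algebra $pMp$ with its normalized trace and the vector $\eta=(x)_{x\in F}\in(pL^2(M)p)^{\oplus F}$. Its asymptotic commutant contains $Q'\cap pM^\omega p$, so it does not intertwine into $L^\omega$. Proposition \ref{prop:relative} gives $A\subset pMp$ with $A\nprec_M L$ and $\|uxu^*-x\|_2\le\eps$ for $u\in\U(A)$ and $x\in F$. Put $P=A'\cap pMp$. By Lemma \ref{lem:average}, $\|x-E_P(x)\|_2\le\eps$ for $x\in F$.

We finish with a limit argument as in \cite[Section 2]{IS21}. By (1), there is a $P$-central positive functional $\Omega_{F,\eps}$ on $p\langle M,e_L\rangle p$ extending $\tau$. The Cauchy--Schwarz inequality gives
\[
|\Omega_{F,\eps}(xY-Yx)|\le2\|x-E_P(x)\|_2\|Y\|\le2\eps\|Y\|\qquad(x\in F,\ Y\in p\langle M,e_L\rangle p).
\]
A weak$^*$ cluster point of these functionals is $Q$-central and extends $\tau$.
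\end{proof}

A different choice of bimodule gives a statement about intersections.

\begin{corollary}\label{cor:intersection}
Let $P,Q$ be subalgebras of a tracial von Neumann algebra $M$. If $P^\omega\cap Q^\omega$ is diffuse, then $A\prec_M Q$ for some diffuse abelian subalgebra $A\subset P$.
\end{corollary}

\begin{proof}
The algebra $P$ is diffuse, because $P^\omega$ is. Take $\eta=e_Q$ in the $P$-$P$-bimodule $L^2(\langle M,e_Q\rangle)$. For $u\in\U(P)$ we have $\ell(u)^2=2\|u-E_Q(u)\|_2^2=2-2\|E_Q(u)\|_2^2$. Thus $P^\omega\cap Q^\omega\subset B$. Theorem \ref{thm:main} with $\eps=1$ gives a diffuse abelian $A\subset P$ with $\|E_Q(u)\|_2^2\ge1/2$ on $\U(A)$. Then \eqref{eq:popa} fails for every net in $\U(A)$.
\end{proof}

\section{Asymptotic commutants and diffuse subalgebras}\label{sec:bimodule}

We keep the notation $\vp,\xi,\Xi,\ell,B$ of Section \ref{sec:B}. If $\vp$ is a trace, then $\xi$ is central. So Theorem \ref{thm:bimodule} follows from Lemma \ref{lem:average} and the next result.

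\begin{theorem}\label{thm:main}
For a diffuse von Neumann algebra $M$, the following are equivalent:
\begin{enumerate}
\item there is a net $(u_i)$ in $\U(M)$ with $u_i\to0$ weakly and $\ell(u_i)\to0$;
\item $B$ is diffuse;
\item for every $\eps>0$ there is a diffuse abelian subalgebra $A\subset M$ such that $\ell(u)\le\eps$ for all $u\in\U(A)$.
\end{enumerate}
\end{theorem}

The implication (3) $\implies$ (1) holds because a diffuse abelian algebra contains a weakly null sequence of unitaries.

For (1) $\implies$ (2), suppose that $B$ has a non-zero finite dimensional summand $Bz$, with basis $b^1,\dots,b^r$. Write $b^j=(b^j_n)^\omega$. For each $n$ choose a member $w_n$ of the net with $\ell(w_n)<1/n$ and $|\vp((b_n^j)^*w_n)|<1/n$ for all $j$. Then $w=(w_n)^\omega$ is a unitary of $B$ orthogonal to $Bz$. This forces $wz=0$, which is impossible.

The proof of (2) $\implies$ (3) consists of five claims. Claim \ref{cl:split} reduces it to the cases where $B$ is of type I or of type II$_1$. Claims \ref{cl:center} and \ref{cl:typeI} handle the first case, and Claims \ref{cl:unique} and \ref{cl:typeII} handle the second. None of the claims requires $M$ to be diffuse. The first is a reindexing argument of the kind used in \cite[Lemma 2.7]{Io15}.

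\begin{claim}\label{cl:split}
Let $c\in\Z(B)$ be the projection such that $Bc$ is of type II$_1$ and $B(1-c)$ is of type I. Then $c\in M$, and $c\Xi=\Xi c$.
\end{claim}

\begin{proof}
We may assume $c\ne0$. Choose pairwise anticommuting self-adjoint elements $s_1,s_2,\dots$ of $Bc$ with $s_i^2=c$. Represent $c$ and $s_i$ by sequences $(c_k)$ and $(s_{i,k})$ of self-adjoint contractions, and put $h=E_M(c)$. For fixed $n$ and distinct $i,j\le n$, each of the numbers
\begin{gather*}
\ell(c_k),\qquad \ell(s_{i,k}),\qquad \|c_k^2-c_k\|_\vp,\qquad \|s_{i,k}^2-c_k\|_\vp,\qquad \|s_{i,k}s_{j,k}+s_{j,k}s_{i,k}\|_\vp,\\
|\vp(c_k)-\vp^\omega(c)|,\qquad |\vp(c_n(c_k-h))|
\end{gather*}
tends to $0$ as $k\to\omega$. Choose $k=k(n)$ so that all of them are less than $1/n$.

Then $c'=(c_{k(n)})^\omega$ is a projection in $B$ with $\vp^\omega(c')=\vp^\omega(c)$. The elements $(s_{i,k(n)})^\omega$ are pairwise anticommuting symmetries of $c'Bc'$. So $c'Bc'$ is of type II$_1$, which gives $c'\le c$ and hence $c'=c$. It follows that
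\[
\vp^\omega(c)=\vp^\omega(cc')=\lim_\omega\vp(c_nh)=\vp(h^2).
\]
Therefore $\|c-h\|_{\vp^\omega}^2=\vp^\omega(c)-\vp(h^2)=0$, and $c\in M$. The constant sequence $c$ represents an element of $B$, so $\ell(c)=0$.
\end{proof}

Let $N=B'\cap M$ be the von Neumann algebra of those elements of $M$ that commute with $B$ inside $M^\omega$.

\begin{claim}\label{cl:center}
Every self-adjoint contraction in $\Z(B)$ is represented by a sequence of self-adjoint contractions in $N$.
\end{claim}

\begin{proof}
For a self-adjoint contraction $a\in M$, put
\[
\kappa(a)=\inf_{\delta>0}\ \sup\big\{\|au-ua\|_\vp:\ u\in\U(M),\ \ell(u)\le\delta\big\}.
\]
We first find a self-adjoint contraction $b\in N$ with $\|a-b\|_\vp\le\kappa(a)$. Let $K_\delta$ be the weak$^*$ closed convex hull of $\{u^*au:u\in\U(M),\ \ell(u)\le\delta\}$, and let $K=\bigcap_{\delta>0}K_\delta$. This set contains $a$ and is convex and weak$^*$ compact, so it has a unique element $b$ of minimal norm $\|\cdot\|_\vp$. Since $\|u^*au-a\|_\vp=\|au-ua\|_\vp$, we have $\|a-b\|_\vp\le\kappa(a)$.

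Let $v=(v_n)^\omega\in\U(B)$, with $v_n$ unitary. Since $\ell$ is subadditive on $\U(M)$, we have $v_n^*bv_n\in K_{\delta+\ell(v_n)}$ for every $\delta>0$. Taking the weak$^*$ limit along $\omega$ gives $E_M(v^*bv)\in K$. As $v$ is in the centralizer of $\vp^\omega$,
\[
\|b\|_\vp\le\|E_M(v^*bv)\|_\vp\le\|v^*bv\|_{\vp^\omega}=\|b\|_\vp.
\]
Equality in the second inequality gives $v^*bv=E_M(v^*bv)$. Equality in the first gives $E_M(v^*bv)=b$. So $b$ commutes with $v$, and $b\in N$.

Now let $z=(z_n)^\omega\in\Z(B)$, where the $z_n$ are self-adjoint contractions. Choose unitaries $u_n$ with $\ell(u_n)\le1/n$ and $\|z_nu_n-u_nz_n\|_\vp\ge\kappa(z_n)-1/n$. The element $(u_n)^\omega$ lies in $B$ and so commutes with $z$. Hence $\lim_\omega\kappa(z_n)=0$. The first part gives self-adjoint contractions $b_n\in N$ with $\lim_\omega\|z_n-b_n\|_\vp=0$, and these represent $z$.
\end{proof}

With $N$ in place of $M$, we can run the construction of \cite[Proposition 7]{Oz04}.

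\begin{claim}\label{cl:typeI}
If $\Z(B)$ is diffuse, then for every $\eps>0$ there is a diffuse abelian subalgebra $A\subset N$ with $\ell(u)\le2\eps$ for all $u\in\U(A)$.
\end{claim}

\begin{proof}
We construct commuting symmetries $s_1,s_2,\ldots\in N$ with $\ell(s_m)<2^{-m}\eps$. Suppose that $s_1,\dots,s_m$ have been chosen, where $m\ge0$, and let $\mathcal P_m$ be the set of minimal projections of the algebra they generate.

The algebra $\Z(B)$ contains a weakly null sequence of symmetries. So there is a symmetry $z\in\Z(B)$ with $|\vp^\omega(qz)|<\vp(q)/3$ for all $q\in\mathcal P_m$. By Claim \ref{cl:center}, $z$ is represented by self-adjoint contractions $z_n\in N$. Since $\mathcal P_m\subset N$, we have $z=\sum_{q\in\mathcal P_m}qzq$. Therefore $z$ is also represented by the symmetries
\[
z_n'=\operatorname{sgn}\Big(\sum_{q\in\mathcal P_m}qz_nq\Big)\in N,
\]
which commute with $s_1,\dots,s_m$. Take $s_{m+1}=z_n'$, where $n$ is such that
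\[
\ell(z_n')<2^{-m-1}\eps\quad\text{and}\quad|\vp(qz_n')|<\vp(q)/3\quad(q\in\mathcal P_m).
\]

By induction, $\vp(q)\le(2/3)^m$ for $q\in\mathcal P_m$. Thus $A=\{s_m:m\ge1\}''$ is diffuse. Every element $g$ of the group generated by the $s_m$ is a product of distinct $s_m$, so $\ell(g)\le\eps$. Now apply Lemma \ref{lem:average}.
\end{proof}

We turn to the type II$_1$ case. For a finite tuple $s=(s_i)$ of symmetries in $M$, define its \emph{defect} by
\[
d(s)=\sum_i\ell(s_i)+\sum_{i<j}\|s_is_j+s_js_i\|_\vp.
\]

\begin{claim}\label{cl:unique}
For every $m\ge1$ and $\eps>0$ there is $\delta>0$ with the following property. If $s$ and $t$ are $2m$-tuples of symmetries in $M$ with defect less than $\delta$, then some $v\in\U(M)$ satisfies $\ell(v)<\eps$ and $\|vt_iv^*-s_i\|_\vp<\eps$ for all $i$.
\end{claim}

\begin{proof}
Otherwise, take a counterexample for each $\delta=1/n$. These represent two $2m$-tuples of pairwise anticommuting symmetries in $B$. By Section \ref{sec:clifford}, the tuples are conjugate by some $(v_n)^\omega\in\U(B)$, with $v_n$ unitary. For $\omega$-almost every $n$, the unitary $v_n$ has the required properties, a contradiction.
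\end{proof}

\begin{claim}\label{cl:typeII}
Suppose that $B$ is of type II$_1$, and let $\eps>0$. There are a non-zero projection $e\in M$, a hyperfinite II$_1$ factor $R\subset eMe$ and a vector $\Xi_\infty$ which is central for $R\oplus(1-e)M(1-e)$ and satisfies $\|\Xi_\infty-\Xi\|\le\eps$. If $\vp$ is a trace, then $e=1$.
\end{claim}

\begin{proof}
Put $\eps_m=2^{-m}\eps$. Choose a decreasing sequence $0<\delta_m\le\eps_m$ such that $\delta_m$ satisfies Claim \ref{cl:unique} for $m$ and $\eps_m$. By lifting anticommuting symmetries from $B$, we find for each $m\ge1$ a $2m$-tuple $s^{(m)}$ of symmetries in $M$ with $d(s^{(m)})<\delta_m$. The first $2m$ entries of $s^{(m+1)}$ also have defect less than $\delta_m$. So there are unitaries $v_m$ with
\begin{equation}\label{eq:vm}
\ell(v_m)<\eps_m,\qquad\|v_ms_i^{(m+1)}v_m^*-s_i^{(m)}\|_\vp<\eps_m\quad(i\le2m).
\end{equation}
We compose the corresponding inner automorphisms. Put
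\[
V_1=1,\qquad V_{m+1}=V_mv_m,\qquad\Xi_m=V_m\Xi V_m^*,\qquad r_i^{(m)}=V_ms_i^{(m)}V_m^*.
\]
Since $\|\Xi_{m+1}-\Xi_m\|=\ell(v_m)$, the vectors $\Xi_m$ converge to some $\Xi_\infty=(\zeta,\eta_\infty)$, and $\|\Xi_\infty-\Xi_m\|\le2\eps_m$. In particular $\|\Xi_\infty-\Xi\|\le\eps$. The vector $\zeta=\lim V_m\xi V_m^*$ is a positive unit vector. Let $e$ be its support. If $\vp$ is a trace, then $\zeta=\xi$ and $e=1$.

Conjugate \eqref{eq:vm} and the inequality $d(s^{(m)})<\eps_m$ by $V_m$, and then replace $\Xi_m$ by $\Xi_\infty$. For distinct $i,j\le2m$ this gives
\begin{align}
\|(r_i^{(m+1)}-r_i^{(m)})\zeta\|&\le5\eps_m,\label{eq:cauchy}\\
\|r_i^{(m)}\Xi_\infty-\Xi_\infty r_i^{(m)}\|&\le5\eps_m,\label{eq:central}\\
\|(r_i^{(m)}r_j^{(m)}+r_j^{(m)}r_i^{(m)})\zeta\|&\le5\eps_m.\label{eq:anti}
\end{align}

By \eqref{eq:cauchy} and the density of $\zeta M$ in $eL^2(M)$, the bounded sequence $r_i^{(m)}e$ converges strongly to some $r_i\in Me$. By \eqref{eq:central},
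\[
(1-e)r_i\zeta=\lim_m(1-e)\zeta r_i^{(m)}=0.
\]
Hence $r_i=\lim_mer_i^{(m)}e$ is a self-adjoint element of $eMe$. For all $i,j$,
\[
r_i^{(m)}r_j^{(m)}e-r_ir_j=r_i^{(m)}(r_j^{(m)}e-r_j)+(r_i^{(m)}e-r_i)r_j\longrightarrow0\quad\text{strongly}.
\]
Thus $r_i^2=e$. Since $\zeta$ is separating for $eMe$, \eqref{eq:anti} shows that the $r_i$ pairwise anticommute.

Next we check that $\Xi_\infty=e\Xi_\infty e$. The projections $a_m=V_m^*(1-e)V_m$ satisfy
\[
\|a_m\|_\vp=\|(1-e)V_m\xi V_m^*\|\longrightarrow\|(1-e)\zeta\|=0,
\]
so they tend to $0$ $*$-strongly. By normality of the two actions, $\|(1-e)\Xi_m\|=\|a_m\Xi\|\to0$ and $\|\Xi_m(1-e)\|=\|\Xi a_m\|\to0$, as required. In particular, $\Xi_\infty$ is central for $(1-e)M(1-e)$.

It follows that $r_i^{(m)}\Xi_\infty=r_i^{(m)}e\Xi_\infty\to r_i\Xi_\infty$ in norm. Also $er_i^{(m)}=(r_i^{(m)}e)^*\to r_i$ weak$^*$, so $\Xi_\infty r_i^{(m)}=\Xi_\infty er_i^{(m)}\to\Xi_\infty r_i$ weakly. By \eqref{eq:central}, $r_i\Xi_\infty=\Xi_\infty r_i$. So $\Xi_\infty$ is central for the von Neumann subalgebra $R\subset eMe$ generated by the $r_i$. The vector $\zeta$ defines a faithful normal trace on $R$, and $R$ is the hyperfinite II$_1$ factor by Section \ref{sec:clifford}.
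\end{proof}

\begin{proof}[Proof of (2) $\implies$ (3) in Theorem \ref{thm:main}]
Let $c$ be as in Claim \ref{cl:split}. Since $c$ commutes with $\Xi$, the seminorm defined on $cMc$ by the vector $c\Xi$ is the restriction of $\ell$. The corresponding asymptotic commutant is $Bc$; normalizing the state does not affect this. The same holds for $1-c$. As $\ell(u_1+u_2)\le\ell(u_1)+\ell(u_2)$, it suffices to prove (3) in each of the two corners. So we may assume that $B$ is of type I or of type II$_1$.

A diffuse finite algebra of type I has diffuse center, so in the first case Claim \ref{cl:typeI} applies. In the second case, let $A$ be a maximal abelian subalgebra of the diffuse algebra $R\oplus(1-e)M(1-e)$ from Claim \ref{cl:typeII}. Then $A$ is diffuse, and $\ell(u)\le2\|\Xi-\Xi_\infty\|\le2\eps$ for $u\in\U(A)$.
\end{proof}

The two constructions leave enough freedom to prevent intertwining as well.

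\begin{proposition}\label{prop:relative}
Let $(\tilde M,\tau)$ be a separable tracial von Neumann algebra and $L\subset\tilde M$ a subalgebra. Suppose that $M=p\tilde Mp$, that $\vp$ is the normalized restriction of $\tau$, and that $B\nprec_{\tilde M^\omega}L^\omega$. Then for every $\eps>0$ there is a subalgebra $A\subset M$ such that $A\nprec_{\tilde M}L$ and $\ell(u)\le\eps$ for all $u\in\U(A)$.
\end{proposition}

\begin{proof}
It suffices to obtain the bound $2\eps$. By Claim \ref{cl:split} and Lemma \ref{lem:intertwining}(1), we may again assume that $B$ is of type I or of type II$_1$. Fix an increasing sequence of finite sets $Y_m\subset(\tilde M)_1$ whose union is $\|\cdot\|_2$-dense in $(\tilde M)_1$.

Suppose that $B$ is of type I. Then $\Z(B)\nprec_{\tilde M^\omega}L^\omega$ by Lemma \ref{lem:intertwining}(3). The symmetries of $\Z(B)$ form a group that generates it, so \eqref{eq:popa} holds for a net of symmetries. Repeat the construction in Claim \ref{cl:typeI}, replacing the condition on $\vp^\omega(qz)$ by
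\[
\|E_{L^\omega}(xzy)\|_2<\tfrac1{m+1}\qquad(x,y\in Y_{m+1}).
\]
We can then choose $n$ so that $s_{m+1}=z_n'$ satisfies both $\ell(s_{m+1})<2^{-m-1}\eps$ and $\|E_L(xs_{m+1}y)\|_2<\frac1{m+1}$ for $x,y\in Y_{m+1}$. The sequence $(s_m)$ satisfies \eqref{eq:popa}, so $A=\{s_m\}''\nprec_{\tilde M}L$. The estimate for $\ell$ on $\U(A)$ is unchanged.

Suppose that $B$ is of type II$_1$. In Claim \ref{cl:typeII} we now choose $s^{(m+1)}$ and $v_m$ recursively, after $s^{(m)}$ and $V_m$. Take pairwise anticommuting symmetries $t_1,\dots,t_{2m}\in B$, represented by sequences of symmetries $(t_{i,n})_n$. For $\omega$-almost every $n$, the tuple $(t_{i,n})_i$ has defect less than $\delta_m$. For these $n$, Claim \ref{cl:unique} gives $w_n\in\U(M)$ with
\begin{equation}\label{eq:wn}
\ell(w_n)<\eps_m,\qquad\|w_nt_{i,n}w_n^*-s_i^{(m)}\|_\vp<\eps_m\quad(i\le2m).
\end{equation}
Let $w_n$ be the unit of $M$ for the remaining $n$, and put $W=(V_mw_n)^\omega\in\U(M^\omega)$.

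Write $B=\MM_{2^m}(\mathbb C)\otimes\MM_2(\mathbb C)\otimes B_0$, where the first factor is generated by $t_1,\dots,t_{2m}$. That factor contains a symmetry $\gamma$ anticommuting with every $t_i$, namely a scalar multiple of $t_1\cdots t_{2m}$. For any $u\in\U(B_0)$, the elements
\[
t_{2m+1}=\gamma\otimes(e_{11}-e_{22})\otimes1,\qquad t_{2m+2}=\gamma\otimes(e_{12}\otimes u+e_{21}\otimes u^*)
\]
extend $(t_i)$ to a $(2m+2)$-tuple of pairwise anticommuting symmetries. By Lemma \ref{lem:intertwining}(2), $B_0\nprec_{\tilde M^\omega}L^\omega$. If a net satisfies \eqref{eq:popa}, then so does the net of its adjoints. We can therefore choose $u$ with
\[
\|E_{L^\omega}(xWt_{2m+2}W^*y)\|_2<1/m\qquad(x,y\in Y_m).
\]
Represent the two new symmetries by sequences of symmetries. Choose $n$ such that \eqref{eq:wn} holds, the last inequality holds in the $n$-th coordinate, and $s^{(m+1)}=(t_{i,n})_{i\le2m+2}$ has defect less than $\delta_{m+1}$. Put $v_m=w_n$. Then \eqref{eq:vm} holds, and
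\[
\|E_L(x\,r_{2m+2}^{(m+1)}\,y)\|_2<1/m\qquad(x,y\in Y_m).
\]
The rest of the proof of Claim \ref{cl:typeII} applies, with $\zeta=\xi$. By \eqref{eq:cauchy}, $\|r_{2m+2}-r_{2m+2}^{(m+1)}\|_\vp\le10\eps_{m+1}$. So the unitaries $r_{2m+2}\in R$ satisfy \eqref{eq:popa}, and we take $A=R$.
\end{proof}

\subsection{Back to extensions without weak spectral gap}
In the type II$_1$ case, the construction moves a whole subalgebra into exact commutation with $R$. This is a tracial counterpart of the result of \cite{Ga20} mentioned in the introduction.

\begin{corollary}
Let $M$ be tracial and $Q\subset M$ a separable subalgebra such that $Q'\cap M^\omega$ is of type II$_1$. Then there are unitaries $V_m\in M$ such that $\theta(x)=\lim_mV_mxV_m^*$ exists in $\|\cdot\|_2$ for every $x\in Q$, and $\theta(Q)$ commutes with a hyperfinite II$_1$ subfactor $R\subset M$. In particular, $Q\mathbin{\overline\otimes}R$ embeds into $M$.
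\end{corollary}

\begin{proof}
Let $(x_j)$ be $\|\cdot\|_2$-dense in $(Q)_1$, and take $\eta=(2^{-j}x_j)_j\in L^2(M)^{\oplus\infty}$. Then $B=Q'\cap M^\omega$. In Claim \ref{cl:typeII}, the convergence of $\Xi_m$ says that $V_mx_jV_m^*$ converges for every $j$. The limit extends to a trace preserving embedding $\theta$ of $Q$, and $\eta_\infty=(2^{-j}\theta(x_j))_j$ is $R$-central.
\end{proof}

Our results also rule out the most natural candidates for solid algebras that are not $\omega$-solid. Given a separable II$_1$ factor $Q$ without property (T), Tan applies Shlyakhtenko's construction (\cite{Sh99}) to a weakly mixing bimodule with almost central vectors, and obtains an irreducible inclusion $Q\subset M$ with $Q'\cap M^\omega\neq\mathbb C1$ (\cite{Ta23}). If $Q$ is non-amenable, Corollary \ref{cor:gap} shows that $M$ is never solid, even when $Q$ is solid and the bimodule is mixing.

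Likewise, let $G$ be a countable non-amenable group with an orthogonal representation on $H$ that has almost invariant unit vectors $\xi_n$ and no non-zero invariant vector. Let $M=\Gamma(H)''\rtimes G$ be the free Bogoljubov crossed product. The semicircular elements $s(\xi_n)$ define a non-zero element of $L(G)'\cap M^\omega$ that is annihilated by $E_M$. Since $L(G)$ has no amenable direct summand, $M$ is not solid.

\end{document}
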